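\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\let\al=\alpha
\let\pa=\partial
\let\om=\omega
\let\la=\lambda
\def\R{\mathbf R}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cF{\mathcal F}
\def\cO{\mathcal O}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Triple-deck flow over a compression ramp]{Attached triple-deck flow over a compression ramp up to the onset of separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct attached solutions of the steady supersonic triple-deck equations over a compression ramp, for an interval of angles along which the minimal wall shear takes every value in $(0,1)$. We also prove that a sufficiently steep ramp admits no attached solution.
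\end{abstract}

\maketitle

\section{Introduction}

Our subject is the steady triple-deck system for supersonic flow over a ramp:
\begin{equation}\label{eq:TD}
\left\{
\begin{aligned}
&u\pa_xu+v\pa_yu-\pa_y^2u=-P'(x),\quad x\in\R,\ y\ge0,\\
&\pa_xu+\pa_yv=0,\\
&u|_{y=0}=v|_{y=0}=0,\qquad \lim_{y\to+\infty}(u-y)=A(x),
\end{aligned}
\right.
\end{equation}
where the pressure $P$ and the displacement $A$ are both unknown and obey Ackeret's law
\begin{equation}\label{eq:law}
P(x)=\al\mathbf 1_{\{x>0\}}-A'(x).
\end{equation}
Here $\al>0$ is the scaled angle of the ramp and $y$ is measured from the wall. The flow must return to the Couette profile $u=y$ at both ends:
\begin{equation}\label{eq:ends}
\lim_{x\to-\infty}(P,A)=(0,0),\qquad \lim_{x\to+\infty}(P,A)=(\al,0).
\end{equation}
The model is due to Neiland \cite{Nei} and to Stewartson and Williams \cite{SW}. It describes the interaction of a laminar boundary layer with a supersonic stream, and the ramp is its standard test case.

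Lighthill \cite{Lig} found that on a flat wall the linearization at $u=y$ has a solution with $P=e^{\kappa x}$, where
\[
\kappa=\gamma^{\frac34}\approx0.827,\qquad \gamma=-3\mathrm{Ai}'(0).
\]
Thus the corner is felt upstream, and the evolution in $x$ is unstable. Stewartson \cite{Ste} solved the linearized ramp problem. In the computations of Rizzetta, Burggraf and Jenson \cite{RBJ}, the flow stays attached up to $\al\approx1.57$ and separates at larger angles. This picture raises three questions.

\begin{itemize}
\item {\bf Problem 1.} Existence of attached flows of finite amplitude, up to the onset of separation.
\item {\bf Problem 2.} Nonexistence of attached flows on a steep ramp.
\item {\bf Problem 3.} Existence of flows with a separation bubble.
\end{itemize}

For a prescribed pressure, the local theory goes back to Oleinik \cite{Olei}, and separation was established by Dalibard and Masmoudi \cite{DM} and by Shen, Wang and Zhang \cite{SWZ}. Duong, Ghoul, Iyer and Maekawa \cite{DGIM} recently constructed a sequence of separation rates.

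For the steady triple deck, the closest results known to us are perturbative and concern the subsonic law $P=|\pa_x|A$. Iyer and Maekawa \cite{IM} proved the local rigidity of the Couette flow, and Dong, Wang, Wu and Zhang \cite{DWWZ} constructed solutions over a small roughness. See \cite{IV,GIM} for the unsteady system. We know of no existence theorem for \eqref{eq:TD}--\eqref{eq:ends} in the literature, even for small $\al$.

We work in the von Mises variables $\psi=\int_0^yu\,dy'$, $w=u^2$, in which \eqref{eq:TD} reads
\begin{equation}\label{eq:VM}
\begin{gathered}
\pa_xw-\sqrt w\,\pa_\psi^2w=-2P',\qquad w(x,0)=0,\qquad \lim_{\psi\to\infty}(w-2\psi)=-2P,\\
A=\int_0^\infty\Big(\frac1{\sqrt{2\psi}}-\frac1{\sqrt w}\Big)d\psi .
\end{gathered}
\end{equation}
Let $\cC$ be the space of continuous functions on $[0,\infty)$ with a finite limit at infinity, with the supremum norm $\|\cdot\|$. Set $\cC_0=\{\phi\in\cC:\phi(0)=0\}$ and
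\[
D=\{\phi\in\cC_0\cap C^2(0,\infty):\sqrt\psi\,\phi''\in\cC\},\qquad \|\phi\|_D=\|\phi\|+\|\sqrt\psi\,\phi''\|.
\]
A solution of \eqref{eq:law}, \eqref{eq:VM} on $I=(-\infty,x_0)$, $x_0\le\infty$, is called \emph{attached} if $\inf_\psi w(x,\psi)/\psi>0$ for each $x\in I$, and if $W=w-2\psi$ satisfies the following:
\begin{itemize}
\item $W\in C(I;D)\cap C^1(I;\cC_0)$, and $W$ is locally H\"older continuous from $I\setminus\{0\}$ to $D$;
\item $\|W(x)\|_D=O(e^{\epsilon x})$ as $x\to-\infty$, for some $\epsilon>0$.
\end{itemize}
In particular $u>0$ off the wall and $\pa_yu(x,0)>0$. Our main result answers {\bf Problems 1 and 2}.

\begin{theorem}\label{thm:main}
There is a number $\al^*\in(0,\infty)$ for which the following statements hold.
\begin{itemize}
\item[1.] Existence: for each $\delta\in(0,1)$ there is $\al_\delta\in(0,\al^*)$ such that, for every $\al\in(0,\al_\delta]$, the problem \eqref{eq:TD}--\eqref{eq:ends} has an attached solution on $\R$ with $\pa_yu(x,0)\ge\delta$. For $\al=\al_\delta$ it can be chosen with
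\[
\min_{x\in\R}\pa_yu(x,0)=\delta .
\]
\item[2.] Structure: these solutions are $C^\infty$ in $\{x\ne0,\ y\ge0\}$ and satisfy $P'>0$, $\pa_y^2u\ge0$ and $\sup_y|u-y|\to0$ as $x\to\pm\infty$. Upstream, $P=ae^{\kappa x}+O(e^{2\kappa x})$ with $a>0$.
\item[3.] Nonexistence: if $\al\ge\al^*$, then \eqref{eq:TD}, \eqref{eq:law} has no attached solution on $\R$, whatever its behavior downstream.
\end{itemize}
\end{theorem}

The starting point is the method by which Wang and Zhang \cite{WZ} proved smoothness for a prescribed favorable pressure. They control $\pa_xw$ at the wall by barriers, and higher derivatives by Schauder estimates on boxes of size $\psi^{3/2}\times\psi$. We use both devices, in Lemmas \ref{lem:barrier} and \ref{lem:box}.

Here, however, $P'$ is adverse and has no a priori bound, and the available bound $0\le\pa_yu\le1$ is exactly critical for the scaling of these boxes. We pass this threshold with a weighted identity for $(\pa_y^2u)^3$, in which the singular wall term is a multiple of $A'$. The growing mode is then removed by shooting. The shooting stays among convex profiles because $\pa_y^2u/u^2$ is monotone in $y$, which forces $P'$ to cross zero transversally.

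We do not prove uniqueness, nor that $\al_\delta$ tends to the exact threshold of nonexistence as $\delta\to0$. Problem 3 remains open.

\section{Local solvability}

Throughout, $\pa_x$ is taken at fixed $\psi$, $dy=d\psi/u$, and integrals without limits are over $(0,\infty)$. We write
\[
q=P',\quad B=-A,\quad \om=\pa_yu,\quad \la=\om(x,0),\quad g=\pa_y^2u,\quad z=q-g,\quad Q=\tfrac12w+P .
\]
Then $\pa_xw=-2z$, $\pa_\psi Q=\om$, $\pa_\psi\om=g/u$, and
\begin{gather}
\pa_xQ=u\pa_\psi^2Q=g,\qquad Q(x,0)=P,\qquad \lim_{\psi\to\infty}(Q-\psi)=0,\label{eq:Q}\\
\pa_x\om=\pa_\psi g,\qquad \pa_xg=u\pa_\psi^2g-\frac{gz}{w},\qquad g(x,0)=q .\label{eq:g}
\end{gather}
Where $W$ is differentiable in $x$ with values in $D$, we also have
\begin{equation}\label{eq:con}
\int\frac z{u^2}\,dy=B'=P-\al\mathbf 1_{\{x>0\}} .
\end{equation}

We first make the constraint linear. For $\phi\in D$, the functions $\phi'$, $\phi/\psi$ and $(\phi'-\phi/\psi)/\sqrt\psi$ depend continuously on $\phi$ as elements of $\cC$, and $\phi'$, $\sqrt\psi\phi''$ vanish at infinity. With $\ell(\phi)=\int\phi\,(2\psi)^{-3/2}d\psi$,
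\begin{equation}\label{eq:interp}
\|\phi/\psi\|\le\|\phi'\|\le C\|\phi\|^{\frac13}\|\sqrt\psi\phi''\|^{\frac23},\qquad |\ell(\phi)|\le C\|\phi\|^{\frac12}\|\phi'\|^{\frac12}.
\end{equation}
Put $r=\sqrt{2\psi}/u$ and $\eta=2\psi(r-1)$, so that $B=\ell(\eta)$ and $P=\eta(\infty)$. The formula
\[
\big(\psi k(\phi/\psi)\big)''=k'(\phi/\psi)\phi''+k''(\phi/\psi)(\phi'-\phi/\psi)^2/\psi
\]
shows that $W\mapsto\eta$ is a smooth diffeomorphism between the open subsets $\{\inf w/\psi>0\}$ and $\{\inf r>0\}$ of $D$. It also turns $\pa_x\eta=r^3z$ into
\begin{equation}\label{eq:eta}
\pa_x\eta=u\eta''-\frac{3(\eta'-\eta/\psi)^2}{r^2\sqrt{2\psi}}+qr^3,\qquad B'=\eta(\infty)-\al\mathbf 1_{\{x>0\}} .
\end{equation}
Here $q$ is the number for which the right side of the first equation vanishes at $\psi=0$. Let
\[
\cX=\cC_0\times\R,\qquad \cD=\{(\eta,B)\in D\times\R:B=\ell(\eta)\},\qquad \cO=\cD\cap\{\inf r>0\}.
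\]
The space $\cD$ is dense in $\cX$, because $D$ is dense in $\cC_0$ and $\ell$ is unbounded for the supremum norm. For $U=(\eta,B)$, system \eqref{eq:eta} has the form $U'=\cF(U)-(0,\al\mathbf 1_{\{x>0\}})$ with $\cF:\cO\to\cX$ smooth.

\begin{lemma}\label{lem:sect}
For each $U\in\cO$, the operator $\cF'(U)$ is sectorial in $\cX$ with domain $\cD$. The spectrum of $\cF'(0)$ in $\{\operatorname{Re}s>0\}$ consists of the simple eigenvalue $\kappa$. It has an eigenvector $U_1$ with $P=1$ and $B=1/\kappa$.
\end{lemma}

\begin{proof}
Let $\operatorname{Re}s\ge0$, $s\ne0$. The bounded solutions of $s\phi=\sqrt{2\psi}\phi''$ are the multiples of $e_s=\mathrm{Ai}'(s^{1/3}\sqrt{2\psi})/\mathrm{Ai}'(0)$. An integration by parts and $\int\mathrm{Ai}=\frac13$ give
\begin{equation}\label{eq:airy}
\ell(1-e_s)=s^{\frac13}/\gamma .
\end{equation}

We claim that for large $|s|$ and $F\in\cC$, the equation $s\phi-u\phi''=F$ has a unique solution $\phi=R(s)F\in D$, and
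\begin{equation}\label{eq:res}
|s|\,\|\phi\|+\|\phi\|_D\le C\|F\| .
\end{equation}
For real $s$ this follows from the maximum principle. By the continuity method it suffices to bound $|s|\|\phi\|$. Suppose the bound fails along $|s_n|\to\infty$, and use $|s_n|^{2/3}\psi$ as the new variable. We obtain $\phi_n$ with $\|\phi_n\|=1$, $|\phi_n(\psi_n)|\ge\frac12$ and
\[
\sigma_n\phi_n-\frac{\sqrt{2\psi}}{r(|s_n|^{-2/3}\psi)}\,\phi_n''\to0\ \text{ uniformly},\qquad \sigma_n=\frac{s_n}{|s_n|}\to\sigma .
\]
If $\psi_n$ is bounded, a subsequence converges to a nonzero multiple of $e_{\sigma r(0)}$ that vanishes at $0$, which is impossible. If $\psi_n\to\infty$, we center at $\psi_n$ and rescale by $\psi_n^{1/4}$. The limit is a nonzero bounded solution of $\sigma\phi=c\phi''$ on $\R$ with $c>0$, which is again impossible. This proves \eqref{eq:res}.

By \eqref{eq:interp} and \eqref{eq:res}, $|\ell(R(s)F)|\le C|s|^{-2/3}\|F\|$. In the same variable, $sR(s)r^3$ is bounded by $C\min(1,\psi)$, and it converges to $r(0)^3(1-e_{\sigma r(0)})$ as $|s|\to\infty$, $s/|s|\to\sigma$. Dominated convergence and \eqref{eq:airy} yield $|\ell(R(s)r^3)|\ge c|s|^{-2/3}$ for large $|s|$.

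Up to terms bounded by $C(\|\phi\|+\|\phi'\|)$, the operator $\cF'(U)$ sends $(\phi,b)$ to $(u\phi''+\mu r^3,0)$, where $\mu$ makes the first component vanish at $\psi=0$. For this principal part, the resolvent equation with data $(F,\beta)$ has the unique solution
\[
b=\frac\beta s,\qquad \phi=R(s)(F+\mu r^3),\qquad \mu=\frac{b-\ell(R(s)F)}{\ell(R(s)r^3)} .
\]
Hence $|\mu|+|s|\|(\phi,b)\|_{\cX}+\|\phi\|_D\le C\|(F,\beta)\|_{\cX}$. The omitted terms have relative bound zero by \eqref{eq:interp}, so $\cF'(U)$ is sectorial.

At $U=0$ we have $\cF'(0)(\phi,b)=(\sqrt{2\psi}\phi''+\mu,\phi(\infty))$, and by scaling $R(s)$ exists whenever $\operatorname{Re}s>0$. The resolvent equation becomes $\phi=R(s)F+\mu(1-e_s)/s$, $b=\ell(\phi)$, with
\[
\mu\big(s^{\frac13}/\gamma-1/s\big)=\beta+F(\infty)/s-s\,\ell(R(s)F).
\]
The factor on the left vanishes only at $s=\kappa$, and that zero is simple. We take $U_1=(1-e_\kappa,1/\kappa)$.
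\end{proof}

\begin{proposition}\label{prop:local}
Let $\al_0\in\R$ and $U_0\in\cO$. There is $h>0$ such that, for all data near $U_0$ and all $\al$ near $\al_0$, the equation $U'=\cF(U)-(0,\al)$ has a solution in
\[
C([0,h];\cD)\cap C^1([0,h];\cX)\cap C^\infty((0,h];\cD).
\]
Its dependence on the data and on $\al$ is Lipschitz in $C([0,h];\cD)\cap C^{1/2}([h/2,h];\cD)$. Any solution with the same data that is H\"older continuous in $\cD$ coincides with it. For $x>0$, the velocity is $C^\infty$ in $(x,y)$ up to the wall.
\end{proposition}

\begin{proof}
Except for the last sentence, this is the local theory of equations $U'=\cF(U)$ with $\cF$ smooth, $\cD$ dense and each $\cF'(U)$ sectorial with domain $\cD$ \cite[Sections 8.1--8.3]{Lun}. We adjoin $\al$ as a constant unknown.

For the last sentence put $\varsigma=\sqrt{2\psi}$. Then
\[
\pa_\varsigma\om=rg,\qquad r^{-2}=2\int_0^1\theta\,\om(x,\theta\varsigma)\,d\theta,\qquad g=q+\tfrac12\pa_xw,\qquad \pa_\varsigma y=r .
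\]
If $r$ and $g$ are smooth in $x$ with values in $C^k_{\rm loc}([0,\infty)_\varsigma)$, these relations give the same with $k+1$. The case $k=0$ is known, and $r>0$.
\end{proof}

\begin{proposition}\label{prop:up}
On a half-line $x<-L$, the equation $U'=\cF(U)$ has solutions $U_\pm$ with
\[
U_\pm=\pm e^{\kappa x}U_1+O(e^{2\kappa x}),\qquad \pa_xU_\pm=\pm\kappa e^{\kappa x}U_1+O(e^{2\kappa x})\quad\text{in }\cD .
\]
For $x<0$, every attached solution is either zero or a translate of the maximal continuation of $U_+$ or $U_-$.
\end{proposition}

\begin{proof}
Let $\cY_\nu(\cX)$ consist of the functions $f$ for which $e^{-\nu x}f$ is bounded and uniformly $\frac12$-H\"older continuous from $(-\infty,0]$ to $\cX$. Define $\cY_\nu(\cD)$ likewise. If $\nu>0$ and $\nu\ne\kappa$, then $\cF'(0)-\nu$ has no imaginary spectrum. By \cite[Section 4.4]{Lun}, the equation $V'=\cF'(0)V+f$ then has a bounded solution operator $T_\nu:\cY_\nu(\cX)\to\cY_\nu(\cD)$. Moreover, a homogeneous solution in $\cY_\nu(\cD)$ is a multiple of $e^{\kappa x}U_1$.

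The quadratic remainder $\mathcal N(U)=\cF(U)-\cF'(0)U$ maps a neighborhood of $0$ in $\cY_\nu(\cD)$ smoothly into $\cY_{2\nu}(\cX)$. The implicit function theorem in $\cY_\kappa(\cD)$ gives, for small $|a|$, a unique small solution $U^a$ of
\[
U=ae^{\kappa x}U_1+T_{2\kappa}\mathcal N(U),
\]
and $U^a$ is smooth in $a$. Uniqueness implies $U^a(x-h)=U^{ae^{-\kappa h}}(x)$ for $h\ge0$, so $\pa_xU^a=\kappa a\pa_aU^a$. Suitable translates give $U_\pm$.

Now let $U$ be attached. By the Lipschitz dependence in Proposition \ref{prop:local}, a translate of $U$ is small in $\cY_\epsilon(\cD)$. We decrease $\epsilon$ so that no $2^j\epsilon$ equals $\kappa$. Since $U-T_{2\epsilon}\mathcal N(U)$ is a multiple of $e^{\kappa x}U_1$, we get $U\in\cY_{\min(2\epsilon,\kappa)}(\cD)$. After finitely many steps $U\in\cY_\kappa(\cD)$, and a further translate equals some $U^a$.
\end{proof}

Let $(-\infty,x_s)$ be the maximal interval of $U_+$. For $t<x_s$ and $\al\ge0$, let $U^{t,\al}$ equal $U_+(x+t)$ for $x\le0$, and continue it maximally to $x>0$ by Proposition \ref{prop:local}. Sections 3 and 4 concern these solutions. They are smooth in $x\ne0$ with values in $\cD$, and $U^{t,0}$ is a translate of $U_+$.

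\section{Regularity estimates}

We first record two consequences of an adverse pressure gradient. In $\{\psi>0\}$, interior regularity allows any number of differentiations in $\psi$, also across $x=0$.

\begin{lemma}\label{lem:convex}
If $q\ge0$ on $(-\infty,x_1]$, then on this interval
\[
0\le g\le\sup_{x\le x_1}\frac q\la,\qquad \la\le\om\le1,\qquad \int(1-\om)\,d\psi=P>0,\qquad B=\int(1-\om)\,dy>0 .
\]
In particular $g(x,\cdot)\not\equiv0$.
\end{lemma}

\begin{proof}
As long as $\om>0$, the function $\zeta=g/\om$ satisfies, by \eqref{eq:g},
\[
\pa_x\zeta=u\pa_\psi^2\zeta+2\zeta\pa_\psi\zeta-\frac qw\zeta,\qquad \zeta(x,0)=\frac q\la .
\]
It tends to zero as $\psi\to\infty$ and as $x\to-\infty$. The maximum principle gives $0\le\zeta\le\sup q/\la$. Hence $\om$ increases from $\la>0$ to $1$, and the condition $\om>0$ persists. The two integrals follow from the limits of $Q-\psi$ and $u-y$.
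\end{proof}

\begin{lemma}\label{lem:box}
Let $q\ge0$ on $(-\infty,x_1]$. For $x\le x_1$ and $h>0$,
\begin{equation}\label{eq:holder}
0\le Q(x,\psi)-Q(x-h,\psi)\le C\big(h^{\frac23}+h^{\frac12}\psi^{\frac14}\big),\qquad P(x)-P(x-h)\le Ch^{\frac23},
\end{equation}
with $C$ absolute. Suppose in addition that $\la(x_1)\ge c>0$. There is $\theta=\theta(c)>0$ such that, for each $\psi_1>0$ and
\[
\mathcal B=\{x_1-\theta\psi_1^{\frac32}\le x\le x_1,\ |\psi-\psi_1|\le\theta\psi_1\},
\]
we have
\begin{equation}\label{eq:box}
\sup_{\mathcal B}g\le C\min\big(\psi_1^{-\frac12},P(x_1)\psi_1^{-\frac32}\big),\qquad \psi_1^k|\pa_\psi^kg(x_1,\psi_1)|\le C\sup_{\mathcal B}g\quad(k=1,2).
\end{equation}
Moreover, $\widetilde Q=\psi_1^{-1}\big(Q(x_1+\psi_1^{3/2}\tilde x,\psi_1\tilde\psi)-Q(x_1,\psi_1)\big)$ is bounded in $C^{2+\frac12,1+\frac14}$ on the rescaled box. These constants depend only on $c$.
\end{lemma}

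\begin{proof}
We have $0\le\pa_xQ\le\sqrt{2\psi}\,\pa_\psi\om$ and $0\le\pa_\psi Q\le1$. Averaging over $[\psi,\psi+d]$ gives
\[
0\le Q(x,\psi)-Q(x-h,\psi)\le d+h\sqrt{2(\psi+d)}/d .
\]
The choice $d=h^{2/3}+h^{1/2}\psi^{1/4}$ proves \eqref{eq:holder}.

If $\theta$ is small, \eqref{eq:holder} shows that $w=2(Q-P)$ lies between $c\psi_1$ and $4\psi_1$ on a box twice as large as $\mathcal B$. As in \cite{WZ}, the rescaled equation
\[
\pa_{\tilde x}\widetilde Q=\sqrt{w/\psi_1}\,\pa_{\tilde\psi}^2\widetilde Q
\]
is uniformly parabolic, and its coefficient is bounded in $C^{\frac12,\frac14}$. The interior Schauder estimates \cite{Kry} apply to $\widetilde Q$ and, by differentiation, to its $\tilde\psi$-derivatives. This gives the H\"older bound and $g\le C\psi_1^{-1/2}$.

Affine functions of $\psi$ solve the same linear equation. We apply the estimates to $Q-\psi\in[0,P]$, and to $Q$ minus its tangent line at $(x_1,\psi_1)$. The latter is $O(\psi_1^{3/2}\sup_{\mathcal B}g)$ on $\mathcal B$ by \eqref{eq:Q}. The rest of \eqref{eq:box} follows.
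\end{proof}

Where $q\ge0$ in the past, we use the quantities
\[
m=\sup_\psi g,\quad J=\int g^2dy,\quad E=\int\frac{g^3}{\om^2}\,d\psi,\quad H=\int g(\pa_yg)^2dy,\quad K=\int\frac{z^2}{u^2}\,dy .
\]
For $x\ne0$, both $z$ and $\pa_xz$ belong to $D$. Together with \eqref{eq:box}, this justifies the integrations by parts below. The first equation of \eqref{eq:g} gives
\begin{equation}\label{eq:energy}
\frac12\frac d{dx}\int(1-\om)^2d\psi+J=q(1-\la).
\end{equation}
The main result of this section says that only separation can stop the solution.

\begin{proposition}\label{prop:cont}
Suppose that $x_0<\infty$, and that $q>0$ and $\la\ge c>0$ on $(-\infty,x_0)$. Then the solution extends beyond $x_0$ in $\cO$.
\end{proposition}

\begin{proof}
We may assume $x_0>0$. By \eqref{eq:holder}, $P$ and $B'$ are bounded near $x_0$. We use Lemmas \ref{lem:conc}, \ref{lem:cubic} and \ref{lem:barrier} below.

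Since $q^2\le m^2\le CE^{2/9}H^{4/9}$, Lemma \ref{lem:cubic} implies $E'+H\le C(1+E)^4$. By Lemma \ref{lem:conc} and $E\le CJ$, there are points $x_R\in(x_0-R^3,x_0)$ with $E(x_R)=o(R^{-1})$ as $R\to0$. For $x_R\le x<x_0$,
\[
(1+E(x))^{-3}\ge(1+E(x_R))^{-3}-CR^3,
\]
and the right side is positive for small $R$. Thus $E$ is bounded and $H$ is integrable near $x_0$. Then $m^{9/2}\le CE^{1/2}H$ is integrable too, and so is $m^3$.

By Lemma \ref{lem:barrier}, $U(x_n)$ converges in $\cD$ to a point of $\cO$ along some sequence $x_n\uparrow x_0$. The lifespan in Proposition \ref{prop:local} is uniform near that point.
\end{proof}

\begin{lemma}\label{lem:conc}
Under the assumptions of Proposition \ref{prop:cont}, $\int_{x_0-R^3}^{x_0}J\,dx=o(R^2)$ as $R\to0$.
\end{lemma}

\begin{proof}
By \eqref{eq:holder}, $Q$ extends continuously to $x=x_0$, where it is convex in $\psi$. Let $\om_0=\pa_\psi Q(x_0,0+)$ and
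\[
Q^R(x,\psi)=R^{-2}\big(Q(x_0+R^3x,R^2\psi)-P(x_0)\big),\qquad x\le0 .
\]
By Lemma \ref{lem:box}, any sequence $R\to0$ has a subsequence along which $Q^R\to Q^0$ locally uniformly. In $\{x\le0,\ \psi>0\}$ the limit is a classical solution of $\pa_xQ^0=u^0\pa_\psi^2Q^0$, with $2c\psi\le(u^0)^2\le2\psi$. It is nondecreasing in $x$, and $Q^0(0,\psi)=\om_0\psi$. The strong maximum principle, applied to $\om_0\psi-Q^0\ge0$, gives $Q^0\equiv\om_0\psi$.

Let $\Delta$ denote the increment between two stations $x'<x''$ in $[x_0-R^3,x_0)$. We have shown that $\Delta Q=o(R^2)$ uniformly for $\psi\le NR^2$, for each fixed $N$. For $\psi\ge NR^2$, \eqref{eq:box} gives $\Delta Q\le CN^{-1/2}R^2$. Hence $\sup_\psi\Delta Q=o(R^2)$.

Put $f=2-\om(x',\cdot)-\om(x'',\cdot)$, which decreases from at most $2$ to $0$. By \eqref{eq:energy} and an integration by parts,
\[
\int_{x'}^{x''}J\,dx\le\Delta P+\frac12\int f\,\pa_\psi\Delta Q\,d\psi\le2\sup_\psi\Delta Q .\qedhere
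\]
\end{proof}

\begin{lemma}\label{lem:cubic}
Suppose that $q\ge0$ on $(-\infty,x]$ and $\la(x)\ge c>0$. Then at $x$, with $C=C(c)$,
\[
E\le CJ,\qquad m^9\le CEH^2,\qquad\text{and, if }x\ne0,\quad E'+\tfrac32H\le3q^2B'+CE^4 .
\]
\end{lemma}

\begin{proof}
The first bound follows from $gu\le C$, which is contained in \eqref{eq:box}. Since $u\ge cy$, we have $\int g^3y\,dy\le CE$. Also $\int(\pa_yg^{3/2})^2dy=\frac94H$. So $g^{3/2}\ge\frac12m^{3/2}$ on an interval of length $m^3/(9H)$ to the right of a maximum point, which gives $m^9\le CEH^2$. H\"older's inequality gives $J\le m^2d+CE^{2/3}d^{-1/3}$ for every $d>0$, and therefore $J\le C(mE)^{1/2}$.

Write $g_y=\pa_yg$. By \eqref{eq:g}, $\pa_x\om=g_y/u$ and $\pa_xg=\pa_y(g_y/u)-gz/u^2$. As $g_y=0$ at the wall,
\[
E'=-6\int\frac{gg_y^2}{\om^2}dy+4\int\frac{g^3g_y}{\om^3}dy-3\int\frac{g^2g_y}{\om u}dy-3\int\frac{g^3z}{\om^2u}dy .
\]
The third term equals
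\[
\int\frac{\pa_y(q^3-g^3)}{\om u}dy=\int(q^3-g^3)\Big(\frac1{u^2}+\frac g{\om^2u}\Big)dy .
\]
Now $q^3-g^3=3q^2z-z^2(2q+g)=3g^2z+z^2(q+2g)$. Using \eqref{eq:con}, we arrive at
\begin{multline*}
E'+6\int\frac{gg_y^2}{\om^2}dy+\int\frac{z^2(2q+g)}{u^2}dy\\
=3q^2B'+4\int\frac{g^3g_y}{\om^3}dy+\int\frac{z^2(q+2g)g}{\om^2u}dy .
\end{multline*}
The last two integrands are at most
\[
\frac{4gg_y^2}{\om^2}+\frac{g^5}{\om^4}\qquad\text{and}\qquad z^2(2q+g)\Big(\frac1{u^2}+\frac{g^2}{\om^4}\Big),
\]
respectively. Since $q,|z|\le m$ and $c\le\om\le1$, it follows that $E'+2H\le3q^2B'+Cm^3J$. Finally,
\[
m^3J\le Cm^{\frac72}E^{\frac12}\le CH^{\frac79}E^{\frac89},
\]
and Young's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:barrier}
In the setting of Proposition \ref{prop:cont}, let $0<x_1<x_0$ and $\int_{x_1}^{x_0}m^3dx<\infty$. Then $\{U(x):x_1\le x<x_0\}$ is relatively compact in $\cO$.
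\end{lemma}

\begin{proof}
We first bound $K$, by a version of the quotient estimate of Guo and Iyer \cite{GI}. Let $\xi=z/w$. From $\pa_xz=u\pa_\psi^2z+gz/w+q'$, $\pa_xu=-z/u$ and
\[
\int\xi\,\pa_\psi^2(w\xi)\,d\psi=-\la\xi(x,0)^2-\int u(\pa_y\xi)^2dy+\int g\xi^2dy,
\]
we obtain
\[
K'+2\int u(\pa_y\xi)^2dy+2\la\xi(x,0)^2=\int(3q+g)\xi^2dy+2q'B' .
\]
The identity $\int\xi^2dy=-2\int y\xi\pa_y\xi\,dy$ and the bound $u\ge cy$ imply
\[
\int\xi^2dy\le CK^{\frac13}\Big(\int u(\pa_y\xi)^2dy\Big)^{\frac23}.
\]
Since $B''=q$, we infer that $(K-2qB')'\le Cm^3K$. Moreover,
\[
q\le\int_1^2(|z|+g)\,d\psi\le CK^{\frac12}+2,
\]
so that $K-2qB'+C\ge K/2$. By Gronwall's inequality $K$ and $q$ are bounded, and then so is $g$ by Lemma \ref{lem:convex}.

For $d>0$, the Cauchy--Schwarz inequality gives
\[
\Big|q(x)-\frac1d\int_d^{2d}g\,d\psi\Big|\le CK^{\frac12}d^{\frac14}.
\]
The average is uniformly continuous in $x$ by Lemma \ref{lem:box}. Hence $q$ is uniformly continuous on $[x_1,x_0)$.

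We now apply a barrier to $\pa_xw=-2z$. Fix $\epsilon>0$ and $\bar x\in[\frac12(x_1+x_0),x_0)$. On $[x_1,\bar x]\times[0,1]$, the function $V=g-q(\bar x)$ is bounded and $|\pa_xV-u\pa_\psi^2V|\le C/\psi$. Let
\[
\Phi=\epsilon+L_1(\bar x-x)+L_2\sqrt\psi,\qquad\text{so that}\qquad \pa_x\Phi-u\pa_\psi^2\Phi\ge-L_1+\frac{\sqrt{2c}\,L_2}{4\psi}.
\]
Choose $L_1$ so that $|V|\le\Phi$ on $\psi=0$ and on $x=x_1$. Then choose $L_2$ so that $|V|\le\Phi$ on $\psi=1$ and the last expression exceeds $C/\psi$. Neither choice depends on $\bar x$. The maximum principle yields
\[
|z(\bar x,\psi)|\le\epsilon+L_2\sqrt\psi\qquad(0\le\psi\le1).
\]

Thus the functions $g(x,\cdot)$ are equicontinuous at $\psi=0$. By Lemma \ref{lem:box} they are equicontinuous on $[0,\infty]$. The family $W$ is bounded in $D$, so $W/\psi$ is equicontinuous on $[0,\infty]$. So is $W$ itself, because $W+2P=2(Q-\psi)$ and $0\le Q(x,\psi)-Q(x_1,\psi)\le C\psi^{-1/2}$. Since $\sqrt\psi\,W''=2g\sqrt\psi/u$, the family $W$ is relatively compact in $D$. Its limit points satisfy $w\ge2c\psi$.
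\end{proof}

\section{Wall shear and pressure estimates}

We begin with three bounds that hold at any station up to which $q\ge0$:
\begin{gather}
1-\la\le C(PJ^2)^{\frac15},\label{eq:laJ}\\
1-\la\le C(PE^2)^{\frac17}\quad\text{and}\quad B\le2\sqrt{(1-\la)P}\qquad\text{if }\la\ge\tfrac12 .\label{eq:laE}
\end{gather}
Indeed, Lemma \ref{lem:convex} gives $1-\om(x,N)\le P/N$ for all $N>0$. By H\"older's inequality,
\[
\om(x,N)^{\frac32}-\la^{\frac32}\le\tfrac32\big(u(x,N)J\big)^{\frac12}\le CN^{\frac14}J^{\frac12},
\]
and $\om(x,N)-\la\le CE^{1/3}N^{1/6}$ if $\la\ge\frac12$. Optimizing in $N$ gives the bounds on $1-\la$. For the last bound, use $B\le\int(1-\om)\psi^{-1/2}d\psi$, where $0\le1-\om\le1-\la$ and $\int(1-\om)d\psi=P$.

Next we determine the range of the upstream states. On a flat wall, this is the self-induced separation computed in \cite{Nei,SW}.

\begin{proposition}\label{prop:free}
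The solution $U_+$ satisfies $q>0$, $x_s<\infty$ and $\inf\la=0$. Its pressure and its displacement $B$ increase to finite limits $P_s$ and $B_s$.
\end{proposition}

\begin{proof}
Far upstream $q>0$. At a first zero of $q$, Lemma \ref{lem:convex} and \eqref{eq:con} would give $0<P=-\int gu^{-2}dy<0$. So $q>0$ throughout. In view of \eqref{eq:holder} and Proposition \ref{prop:cont}, it only remains to exclude $x_s=\infty$. In that case $B\ge cx$ and $P\le Cx^{2/3}$ for large $x$.

Let $y_1(x)$ be the height at which $u=1$. Then $B\le y_1+P$, so $y_1\ge cx/2$ for large $x$. Since $w\ge2\psi-2P$, the function $S=\int(1-u)_+d\psi$ is at most $P+\frac12$. Furthermore,
\[
S'=\int_0^{y_1}(q-g)\,dy\ge qy_1-1 .
\]
Integration over $[L,2L]$ gives $P(2L)-P(L)\le C$. Hence $P\le C\log x$.

By \eqref{eq:energy}, some $x\in[L,2L]$ has $J\le CL^{-1}\log L$. For large $L$, \eqref{eq:laJ} gives $\la(x)\ge\frac12$. Then \eqref{eq:laE} gives $B(x)\le C\sqrt{\log L}$, which contradicts $B\ge cL$.
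\end{proof}

\begin{lemma}\label{lem:stab}
Let $\al\le\bar\al$, and suppose that $q>0$ and $P<\al$ on $[0,x_2)$, where $x_2\le\infty$. Assume that for some $\bar x\in[0,x_2)$,
\[
J(\bar x)+\sup_{x<x_2}P(x)-P(\bar x)\le\epsilon .
\]
If $\epsilon\le\epsilon_0(\bar\al)$, then $1-\la\le C(\bar\al)\epsilon^{1/10}$ on $[\bar x,x_2)$.
\end{lemma}

\begin{proof}
By \eqref{eq:laJ}, $1-\la(\bar x)\le C\epsilon^{2/5}$. Then \eqref{eq:energy} gives
\[
\int_{\bar x}^{x_2}J\,dx\le\tfrac12(1-\la(\bar x))P(\bar x)+\epsilon\le C\epsilon^{\frac25}.
\]
Here $B'<0$. As long as $\la\ge\frac12$ and $E\le1$, Lemma \ref{lem:cubic} gives $E'\le CE\le CJ$. Therefore $E\le C\epsilon^{2/5}$, and $1-\la\le C\epsilon^{4/35}$ by \eqref{eq:laE}. For small $\epsilon$ these bounds improve the two assumptions, which therefore persist.
\end{proof}

The next proposition is the key to the shooting argument.

\begin{proposition}\label{prop:trans}
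If $x_1>0$ is the first zero of $q$, then $q'(x_1)<0$.
\end{proposition}

\begin{proof}
Let $\Lambda=g\pa_\psi w-w\pa_\psi g$. Lemma \ref{lem:mono} below gives $\Lambda\ge0$. Suppose that $q'(x_1)=0$. At $x_1$ we then have $z=-g$ and $\pa_xz=-\pa_xg$. Differentiating \eqref{eq:con} and using \eqref{eq:g}, we find
\[
0=q=B''=\int\Big(\frac{\pa_xz}{u^3}+\frac{3z^2}{u^5}\Big)d\psi=\int\Big(\frac{2g^2}{u^5}-\frac{\pa_\psi^2g}{w}\Big)d\psi=\int\frac{\pa_\psi\Lambda}{w^2}\,d\psi .
\]
Since $z,\pa_xz\in D$, both $g$ and $u\pa_\psi^2g$ are $O(\psi)$ at the wall. So $\pa_\psi\Lambda=O(\psi^{3/2})$ and $\Lambda=O(\psi^{5/2})$. We may thus integrate by parts to get $\int\Lambda\om w^{-3}d\psi=0$.

Hence $\Lambda\equiv0$ at $x_1$, and $g$ is a multiple of $w$. As $g$ is bounded, it vanishes identically. This contradicts Lemma \ref{lem:convex}.
\end{proof}

\begin{lemma}\label{lem:mono}
If $q>0$ on $(-\infty,x_1)$ and $x_1>0$ lies in the interval of existence, then $g/w$ is nonincreasing in $\psi$ for all $x\le x_1$.
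\end{lemma}

\begin{proof}
Let $\rho=g/w$ and $\Lambda=-w^2\pa_\psi\rho$. By \eqref{eq:g},
\[
\pa_x\rho=-u^{-3}\pa_\psi\Lambda+\rho^2+q\rho/w .
\]
Differentiation in $\psi$ leads to
\[
\pa_x\Lambda=u\pa_\psi^2\Lambda-\frac{3\om}u\pa_\psi\Lambda+\frac{6g-3q}w\Lambda+\frac{2qg\om}w .
\]
Since $\pa_x\om-u\pa_\psi^2\om=g\om/w$, the function $\Gamma=\Lambda/(2\om)=g-w\pa_\psi g/(2\om)$ satisfies
\begin{equation}\label{eq:Gamma}
\pa_x\Gamma=u\pa_\psi^2\Gamma+\Big(\frac{2g}\om-\frac{3\om}u\Big)\pa_\psi\Gamma+\frac{2g-3q}w\Gamma+\frac{qg}w .
\end{equation}

By \eqref{eq:box}, $\Gamma\to0$ uniformly as $\psi\to\infty$ and as $x\to-\infty$. The function $g$ is continuous up to the wall and $\psi^2\pa_\psi^2g$ is bounded. By interpolation, $\psi\pa_\psi g\to0$ as $\psi\to0$, locally uniformly in $x$. So $\Gamma$ is continuous up to the wall, including the corner, and $\Gamma(x,0)=q\ge0$.

We claim that $(2g-3q)/w<k(x)$ for some continuous $k\in L^1(-\infty,x_1)$. Away from $x=0$ the quotient is at most $-2z/w\le C\|\pa_xU\|_{\cD}$, which is locally bounded and is $O(e^{\kappa x})$ upstream. Near $x=0$ it is negative close to the wall, because $q(0)>0$, and it is bounded elsewhere. This proves the claim.

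By \eqref{eq:Gamma}, the function $\Gamma\exp(-\int_{-\infty}^xk)$ cannot attain a negative minimum. Thus $\Gamma\ge0$.
\end{proof}

\section{Attached flows over the ramp}

We now prove Theorem \ref{thm:main}.

\begin{proof}
\emph{Step 1. Steep ramps.}
Consider any attached solution, and let $M(x)=\sup_{x'\le x}P(x')\ge0$. The maximum principle for \eqref{eq:Q} gives $Q-\psi\le M$. Hence, by \eqref{eq:VM},
\begin{equation}\label{eq:AM}
w\le2\psi+2(M-P),\qquad A\le\sqrt{2(M-P)} .
\end{equation}
In particular, $M$ is constant on any interval where $A>0$. Along $U_-$ this shows that $M=0$, $P<0$ and $A>0$ persist. By Propositions \ref{prop:up} and \ref{prop:free}, we therefore always have $M(0)\le P_s$ and $A(0)\ge-B_s$.

Let $\al>2\max(P_s,B_s)$, and suppose that $A\le0$ and $P\le\al/2$ on $[0,x_2]$. By \eqref{eq:law},
\[
\int_0^{x_2}(\al-P)\,dx\le B_s,\qquad\text{so}\quad x_2\le1 .
\]
By \eqref{eq:AM}, $2u(1+\psi)^{-2}\le(1+w)(1+\psi)^{-2}\le1+2(\al-P)$. It follows that
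\[
\Phi=P_s+\frac{\al}{2(1+\psi)}\exp\int_0^x\big(1+2(\al-P)\big)dx'
\]
satisfies $\pa_x\Phi\ge u\pa_\psi^2\Phi$, and therefore $Q-\psi\le\Phi$. Since $P\le Q$, the choice $\psi=\sqrt\al$ gives $P\le P_s+C\sqrt\al$ on $[0,x_2]$.

Fix $\al^*$ so large that this bound is less than $\al/2$ for all $\al\ge\al^*$. By continuity we obtain
\begin{equation}\label{eq:steep}
\al\ge\al^*\ \text{ and }\ A\le0\text{ on }[0,x]\quad\Longrightarrow\quad M(x)<\al/2\ \text{ and }\ x\le1 .
\end{equation}
If the solution exists on $\R$, there is thus $x_2\ge0$ with $A(x_2)\ge0$ and $M(x_2)<\al/2$. Beyond $x_2$, the function $A$ is positive, $M$ is constant, and
\[
A'=\al-P\ge\al-M+\tfrac12A^2 .
\]
So $A$ blows up at a finite distance. This proves part 3.

\medskip
\emph{Step 2. The shooting alternatives.}
Consider $U^{t,\al}$ for $t<x_s$ and $0\le\al\le\al^*$. If $P(0)\ge\al$, put $x_1=0$. Otherwise let $[0,x_1)$ be the maximal interval on which the solution exists with $q>0$ and $P<\al$. Let
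\[
\underline\la(t,\al)=\inf_{x<x_1}\la(x).
\]
Each pair $(t,\al)$ belongs to exactly one of four sets.
\begin{itemize}
\item[$\mathsf O$:] The solution exists at $x_1$ and $P(x_1)\ge\al$. Then $q(x_1)>0$. This is clear if $x_1=0$. Otherwise $q(x_1)=0$ would give $0=B'=-\int gu^{-2}dy<0$.
\item[$\mathsf T$:] The solution exists at $x_1$, with $P(x_1)<\al$ and $q(x_1)=0$. Then $q'(x_1)<0$ by Proposition \ref{prop:trans}.
\item[$\mathsf S$:] The solution ends at $x_1<\infty$. Then $\underline\la=0$ by Proposition \ref{prop:cont}.
\item[$\mathsf G$:] $x_1=\infty$.
\end{itemize}
The exits in $\mathsf O$ and $\mathsf T$ are transversal. By Proposition \ref{prop:local}, these two sets are relatively open, and $x_1$ and $\underline\la$ are continuous on them. The line $\al=0$ lies in $\mathsf O$. By Lemma \ref{lem:convex} and \eqref{eq:steep}, the line $\al=\al^*$ does not meet $\mathsf O\cup\mathsf G$.

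Let $(t,\al)\in\mathsf G$. Since $B>0$, $B'=P-\al$ and $P$ increases, we have $P\to\al$. By \eqref{eq:energy}, $J$ is integrable at $+\infty$. So Lemma \ref{lem:stab} applies at suitable large $\bar x$ with arbitrarily small $\epsilon$, and $\la\to1$. Now \eqref{eq:laE} gives $B\to0$, and $0\le y-u\le B$.

Together with Propositions \ref{prop:local} and \ref{prop:up}, this shows that every point of $\mathsf G$ yields an attached solution of \eqref{eq:TD}--\eqref{eq:ends} with the properties in part 2. Its wall shear attains the minimum $\underline\la\in(0,1)$.

\medskip
\emph{Step 3. The function $\underline\la$.}
We claim that $\underline\la$ is continuous. At a point of $\mathsf S$ this follows from continuous dependence on compact subsets of $[0,x_1)$.

At a point of $\mathsf G$, choose $\bar x$ with $J(\bar x)+\al-P(\bar x)<\epsilon$. This inequality and $x_1>\bar x$ remain true for nearby parameters, since $J(\bar x)$ is continuous by \eqref{eq:box} and dominated convergence. Lemma \ref{lem:stab} then keeps $\la$ close to $1$ on $[\bar x,x_1)$. For small $\epsilon$ the infimum is therefore taken over $(-\infty,\bar x]$, where it varies continuously. This proves the claim.

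By Proposition \ref{prop:free}, $\underline\la\to0$ as $t\uparrow x_s$, uniformly in $\al$. To study $t\to-\infty$, fix a small $\epsilon>0$. Choose $h>0$ with $Ch^{2/3}\le\epsilon/4$, where $C$ is the constant in \eqref{eq:holder}. For all sufficiently negative $t$,
\[
P(0)\le\epsilon/4,\qquad B(0)<\epsilon h/2,\qquad J(0)\le\epsilon .
\]
If $\al<\epsilon$, then $P\le\epsilon$ up to $x_1$. If $\al\ge\epsilon$, then $P\le\epsilon/2$ and $B'\le-\epsilon/2$ on $(0,\min(h,x_1))$. Since $B>0$, this forces $x_1<h$.

In both cases Lemma \ref{lem:stab} applies with $\bar x=0$, unless $x_1=0$, when there is nothing to prove. Hence $\underline\la\to1$ as $t\to-\infty$, uniformly in $\al$. Moreover, $(t,\al)\in\mathsf T$ whenever $\al\ge\epsilon$ and $t$ is sufficiently negative.

\medskip
\emph{Step 4. Conclusion.}
Fix $\delta\in(0,1)$ and a small $\epsilon>0$. Choose $t_0<t_1<x_s$ such that $\underline\la>\delta$ for $t\le t_0$, $\underline\la<\delta$ for $t\ge t_1$, and $(t_0,\al)\in\mathsf T$ for $\al\ge\epsilon$. Let
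\[
Z=\big([t_0,t_1]\times[0,\al^*]\big)\setminus(\mathsf O\cup\mathsf T).
\]
A path from the bottom of the rectangle to its top starts in $\mathsf O$ and ends outside $\mathsf O$. As $\mathsf O$ and $\mathsf T$ are open and disjoint, the path meets the compact set $Z$.

We use two standard facts of plane topology \cite{Why}. First, a compact subset of a rectangle that meets every path from bottom to top contains a continuum joining the vertical sides. Second, each component of a proper closed subset of a continuum meets the relative boundary of that subset. They give a continuum in $Z\cap\{\underline\la\ge\delta\}$ joining the side $t=t_0$ to $\{\underline\la=\delta\}$. This continuum avoids $\mathsf S$, so it lies in $\mathsf G$. It contains a point with $\al<\epsilon$.

The set $\mathsf G\cap\{\underline\la=\delta\}=Z\cap\{\underline\la=\delta\}$ is thus nonempty and compact, and it does not depend on $\epsilon$. Let $\al_\delta\in(0,\al^*)$ be the least value of $\al$ on it. The projection of our continuum to the $\al$-axis is an interval containing $[\epsilon,\al_\delta]$. Since $\epsilon$ is arbitrary, every $\al\in(0,\al_\delta]$ occurs at a point of $\mathsf G$ with $\underline\la\ge\delta$. This gives parts 1 and 2.
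\end{proof}

\end{document}
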